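\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\title[A negative answer to Martinet's question]{Finite 2-class field towers of rank four:\\ a negative answer to Martinet's question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Golod--Shafarevich theorem, an imaginary quadratic field whose class group has $2$-rank at least $5$ has an infinite $2$-class field tower. Martinet asked in 1978 whether $2$-rank $4$ is enough. We show that it is not. A positive proportion of the imaginary quadratic fields of $2$-rank $4$ have a tower of length exactly $3$, and for these fields we determine every $2$-class group in the tower. For example, the tower of $\Q(\sqrt{-14322})$ has degree $2^{26}$. The proof is unconditional and uses no machine computation.
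\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an imaginary quadratic field, and let $k=k_0\subseteq k_1\subseteq\cdots$ be its $2$-class field tower, so that $\Gal(k_{n+1}/k_n)\cong\Cl_2(k_n)$. The basic problem is to decide when this tower is finite.

\subsection*{Previous results}
The tower is infinite if $\Cl_2(k)$ has rank at least $5$, by the Golod--Shafarevich theorem \cite{GS} in the form due to Gasch\"utz and Vinberg. Martinet \cite{Ma} asked whether the same is true in rank $4$, that is, when exactly five primes ramify in $k$. The affirmative answer is often called Martinet's conjecture.

It has been proved when the $4$-rank is at least $3$ (Hajir \cite{Ha}, improving on Koch), and when exactly one of the five prime discriminants is negative (Mouhib \cite{Mo}). Many further cases are due to Benjamin \cite{Be}, Sueyoshi \cite{Su} and V.~Wang \cite{Wa}; the last paper surveys the problem. No finite tower of rank $4$ was known. Boston and J.~Wang \cite{BW} gave extensive computational evidence, but not a proof, that the tower of $\Q(\sqrt{-5460})$ is finite.

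On the finite side, Bush \cite{Bu} found the first towers of length $3$, for three fields of rank $2$, by a computer search among $2$-groups. Nover \cite{No} extended this method to some fields of rank $3$.

\subsection*{New results}
Write the discriminant of $k$ as a product $D=\prod d_i$ of five prime discriminants, and let $p_i$ be the prime dividing $d_i$. For $i\ne j$ define $a_{ij}\in\F_2$ by the Kronecker symbol
\[ (-1)^{a_{ij}}=\Bigl(\frac{d_j}{p_i}\Bigr). \]
Call $k$ \emph{pentagonal} if all the $d_i$ are negative and they can be indexed by $\Z/5$ so that
\[ a_{ij}=1\iff j\in\{i+1,\,i+2\}. \]

\begin{thm}\label{A}
Let $k$ be pentagonal, and let $h_i$ be the $2$-class number of $K_i=\Q(\sqrt{d_id_{i+1}d_{i+2}})$. Then the $2$-class field tower of $k$ is finite, of length exactly $3$, and
\[ \Cl_2(k)\cong(\Z/2)^4,\qquad
\Cl_2(k_1)\cong\Z/2\times\prod_{i\in\Z/5}\Z/h_i,\qquad
\Cl_2(k_2)\cong(\Z/2)^5 . \]
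In particular, the maximal unramified $2$-extension of $k$ has degree $2^{10}h_0h_1h_2h_3h_4$ over $k$.
\end{thm}

For example, $(d_0,\dots,d_4)=(-8,-11,-3,-31,-7)$ is pentagonal and gives $k=\Q(\sqrt{-14322})$. The fields $K_i$ have discriminants $-264$, $-1023$, $-651$, $-1736$, $-616$ and class numbers $8,16,8,24,8$. The three steps of the tower therefore have groups $[2,2,2,2]$, $[2,8,8,8,8,16]$ and $[2,2,2,2,2]$. An example with odd discriminant is $(-3,-19,-7,-11,-71)$.

\begin{cor}
Martinet's question has a negative answer, and the Golod--Shafarevich bound $5$ is sharp. Among imaginary quadratic fields of $2$-rank $4$, ordered by $|D|$, those with a finite $2$-class field tower have lower density at least $3/2048$.
\end{cor}

\begin{proof}
Even discriminants have density zero in this family. For odd $D$, list the primes in increasing order. The $2^4\cdot2^{10}$ possibilities for the signs of the $d_i$ and the symbols $a_{ij}$ with $i<j$ are equidistributed \cite{Ge}. They determine the other symbols by quadratic reciprocity. Exactly $5!/5=24$ of them are pentagonal.
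\end{proof}

I also know of no earlier infinite family of imaginary quadratic fields whose $2$-class field towers were proved to have length exactly $3$.

The method applies to other patterns of symbols. Index the $d_i$ by $1,\dots,5$, assume $d_1,d_2,d_3<0<d_4,d_5$, and consider the following types. Column $i$ lists the $j$ with $a_{ij}=1$.
\[
\begin{array}{c|ccccc|l}
&1&2&3&4&5&\\ \hline
\mathrm{I}&245&345&14&1235&124&\\
\mathrm{II}&245&34&15&125&134&\text{e.g. }D=-9240,\ -15015\\
\mathrm{III}&2345&34&45&1235&134&\\
\mathrm{IV}&24&1345&145&235&234&\text{e.g. }D=-7140
\end{array}
\]

\begin{thm}\label{B}
If $k$ is of type I, II, III or IV, then the Galois group of its $2$-class field tower is $2$-adic analytic. The tower is finite if the following case of the Fontaine--Mazur conjecture holds.
\begin{itemize}
\item[(FM)] Every continuous, irreducible, odd, finitely ramified representation $G_\Q\to\mathrm{GL}_2(\overline\Q_2)$ with finite inertia at $2$ has finite image.
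\end{itemize}
\end{thm}

Pan \cite[Theorem 1.0.4]{Pa} proved that such a representation comes from a classical form of weight one, and so has finite image, provided that it is pro-modular. Pro-modularity is the main theorem of the recent preprint \cite{OA}. I have not verified that preprint, so (FM) is kept as a hypothesis. It is not used for Theorem~\ref{A}. With (FM), types I--III add $3\cdot120$ patterns to the count above, and the density in the Corollary rises to $3/128$. Neither theorem covers $\Q(\sqrt{-5460})$.

\subsection*{Method}
We study the Galois group of the tower over $\Q$. It is generated by five involutions, and the Kronecker symbols give the leading terms of its relations, as in the work of Fr\"ohlich and Koch \cite{Ko}. We pass to Lazard's graded Lie algebra with its squaring operator. Labute and Min\'a\v c \cite{LM} used this algebra to show that certain Galois groups are large. In the pentagonal case it turns out to be very small, and complex conjugation acts as inversion to first order. This forces the group to be solvable, and hence finite.

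Finiteness is proved in \S\ref{fin}, the rest of Theorem~\ref{A} in \S\ref{exact}, and Theorem~\ref{B} in \S\ref{more}. The passage from an analytic tower group to the Fontaine--Mazur conjecture in \S\ref{more} follows the strategy used for odd $p$ and rank $2$ in \cite{AP,Lu}.

\section{Preliminaries}\label{prelim}

Subgroups are closed and generation is topological. We write $[a,b]=a^{-1}b^{-1}ab$, and $H^n$ for the subgroup of $H$ generated by $n$th powers.

\subsection*{The Galois group}
Let $L=\bigcup k_n$, $\Gamma=\Gal(L/\Q)$ and $G=\Gal(L/k)$. These are pro-$2$ groups, and $\Gal(L/k_n)$ is the $n$th derived subgroup of $G$.

Choose a prime of $L$ above $p_i$. Since $L/k$ is unramified, its inertia group has order $2$; let $x_i$ be the generator. The maximal elementary abelian subextension of $L/\Q$ is the genus field, generated by the $\sqrt{d_j}$, and $x_i$ changes the sign of $\sqrt{d_i}$ only. So the $x_i$ form a minimal generating set of $\Gamma$.

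A Frobenius element $y_i$ at the chosen prime normalizes $\langle x_i\rangle$, and therefore commutes with $x_i$. Let $c$ be a complex conjugation. After multiplying $y_i$ by $x_i$ if necessary, we have
\begin{equation}\label{arith}
x_i^2=c^2=[x_i,y_i]=1,\qquad
y_i\equiv\prod_{j\ne i}x_j^{a_{ij}},\qquad
c\equiv\prod_{d_j<0}x_j,
\end{equation}
where the congruences are modulo the Frattini subgroup.

\subsection*{The graded Lie algebra}
Let $H$ be a pro-$2$ group generated by finitely many involutions $x_i$. Let $H=H_1\supseteq H_2\supseteq\cdots$ be its lower central series, and put $\gr_nH=H_n/H_{n+1}$. The commutator makes $\gr H=\bigoplus\gr_nH$ a Lie ring generated in degree $1$. Since $\gr_1H$ is killed by $2$, so is $\gr H$. Thus $H_{n+1}=H_n^2[H_n,H]$.

We will use the identities
\begin{equation}\label{id}
(ab)^2=a^2b^2[b,a]^b,\qquad [a^2,b]=[a,b]\,[[a,b],a]\,[a,b].
\end{equation}
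They show that for $n\ge2$ squaring induces a linear map $\pi:\gr_nH\to\gr_{n+1}H$, and that $\pi$ commutes with the adjoint action on $\gr_{\ge2}H$. Taking $a$ to be an involution in the second identity gives
\begin{equation}\label{inv}
X^2=\pi X\qquad\text{for }X=\ad a,\quad a^2=1.
\end{equation}
Put $X_i=\ad x_i$ and $m_{ij}=m_{ji}=[x_i,x_j]\in\gr_2H$. By \eqref{inv} and the Jacobi identity,
\begin{equation}\label{jac}
X_im_{ij}=X_jm_{ij}=\pi m_{ij},\qquad X_im_{jl}+X_jm_{il}+X_lm_{ij}=0.
\end{equation}
In $\gr\Gamma$, the relations \eqref{arith} give in addition
\begin{equation}\label{rel}
\sum_{j\ne i}a_{ij}m_{ij}=0,\qquad X_c:=\ad c=\sum_{d_j<0}X_j .
\end{equation}

\section{Finiteness}\label{fin}

In this section and the next, $k$ is pentagonal and indices lie in $\Z/5$. Let $F$ be the free pro-$2$ product of five groups $\langle x_i\rangle$ of order $2$. It maps onto $\Gamma$. Put
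\[ r_i=m_{i,i+1}+m_{i,i+2}\in\gr_2F. \]
Let $J$ be the smallest $\pi$-stable ideal of $\gr F$ containing the $r_i$, and put $M=\gr_{\ge2}F/J$. By \eqref{rel}, $\gr_{\ge2}\Gamma$ is a quotient of $M$. Let $m_i\in M_2$ be the common image of $m_{i,i+1}$ and $m_{i,i+2}$. These five elements span $M_2$.

\begin{lemma}\label{pent}
There is an element $z\in M_3$ such that $\pi z=0$, $X_jz=0$ for all $j$, and
\[
X_jm_i=\begin{cases}\pi m_i& j=i,\ i+1,\ i+2,\\ z& j=i+3,\\ 0& j=i+4.\end{cases}
\]
Consequently:
\begin{enumerate}
\item[(a)] $M$ is spanned by $z$ and the elements $\pi^nm_i$, $n\ge0$;
\item[(b)] $X_c=\pi$ on $M_n$ for $n\ge3$;
\item[(c)] $[M_2,M_2]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first case is \eqref{jac}. Also by \eqref{jac}, the following holds in $\gr F$:
\begin{equation}\label{s}
X_im_{i+1,i+2}=X_{i+1}m_{i,i+2}+X_{i+2}m_{i,i+1}=(\pi+X_{i+1}+X_{i+2})\,r_i .
\end{equation}
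So $X_im_{i+1}=0$ in $M$, which is the third case.

Put $z_i=X_{i+3}m_i$. The Jacobi identity for $i,i+2,i+3$ reads
\[ X_im_{i+2}+X_{i+2}m_{i+3}+X_{i+3}m_i=0, \]
that is, $z_{i+2}=z_i$. So all the $z_i$ equal one element $z$. It lies in the image of every $X_j$, so $X_jz=\pi z$ by \eqref{inv}. Since $r_0$ acts as zero on $M$,
\[ 0=X_0(X_1+X_2)m_2+(X_1+X_2)X_0m_2=X_0\pi m_2+(X_1+X_2)z=\pi z. \]
This proves the formulas.

Part (a) follows because $M_{n+1}=\sum_jX_jM_n$. Since $X_c=\sum_jX_j$, we have $X_cm_i=\pi m_i+z$, and (b) follows. Finally, $X_jX_lm_i$ equals $\pi^2m_i$ if $j,l\in\{i,i+1,i+2\}$, and $0$ otherwise. So $\ad m_{jl}=X_jX_l+X_lX_j$ kills $M_2$, which is (c).
\end{proof}

Put $e_i=[x_i,x_{i+2}]$, an element representing $m_i$. By (a), for $n\ge4$ the space $\gr_n\Gamma$ is spanned by the $\pi^{n-2}m_i$. Any five elements of $\Gamma_n$ representing these classes generate $\Gamma_n$, because their powers span all the later graded pieces.

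\begin{prop}\label{solv}
The group $\Gamma_5$ is abelian and contains $\Gamma''$. Hence $L=k_3$, and $\Gamma$ is finite.
\end{prop}

\begin{proof}
Put $w_i=[e_i^2,c]$. Since $c^2=1$, we have $w_i^c=w_i^{-1}$. By Lemma~\ref{pent}(b), $w_i$ represents $\pi^2m_i$. So the $w_i$ generate $W=\Gamma_4$, the $w_i^2$ generate $\Gamma_5$, and the $w_i^4$ generate $\Gamma_6$.

Let $V_0=[W,W]$ and $V_{j+1}=V_j^2[V_j,W]$. These subgroups are normal in $\Gamma$, and $V_0\subseteq\Gamma_8\subseteq\Gamma_6$. By \eqref{id},
\[ [w^2,v]\in V_1\quad\text{and}\quad [w^4,v]\in V_2\qquad(v,w\in W). \]

Work in $W/V_2$. The image of $\Gamma_6$ is central, and it is generated by elements that $c$ inverts. So $c$ inverts all of it. In particular $V_0/V_2$ is central and is inverted by $c$. On the other hand, commutators in $W/V_2$ are now bilinear, so
\[ [w_i,w_j]^c=[w_i^{-1},w_j^{-1}]\equiv[w_i,w_j]\pmod{V_2}. \]
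Thus $c$ both fixes and inverts $V_0/V_2$, which therefore has exponent at most $2$. This says that $V_1=V_2=V_1^2[V_1,W]$. As $W$ is a pro-$2$ group, it follows that $V_1=1$. So squares are central in $W$, and $\Gamma_5$ is abelian.

By Lemma~\ref{pent}(c), $\Gamma''=[\Gamma_2,\Gamma_2]\subseteq\Gamma_5$. Hence $G'''=1$ and $L=k_3$. This is a number field because class numbers are finite.
\end{proof}

This already proves the finiteness statement in Theorem~\ref{A}, and the Corollary.

\section{The class groups in the tower}\label{exact}

We recall R\'edei's theorem \cite{Re}. For an imaginary quadratic field with $t$ ramified primes, complete $(a_{ij})$ to a square matrix with row sums zero. Then the $4$-rank of the class group is $t-1$ minus the rank of this matrix. The rank is $4$ for $k$, and $1$ for each $K_i$. Hence
\begin{equation}\label{redei}
\Cl_2(k)\cong(\Z/2)^4,\qquad \Cl_2(K_i)\cong\Z/2\times\Z/(h_i/2),\qquad 8\mid h_i .
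\end{equation}
In particular $G'=\Gamma_2$. Put $N=\Gamma_2$ and $C=N'$. We must determine $N/C\cong\Cl_2(k_1)$ and $C\cong\Cl_2(k_2)$.

\subsection{The relations in low degree}
Let $R$ be the kernel of $F\to\Gamma$, so $R\subseteq F_2$. Define $R_2=R$ and $R_{n+1}=R_n^2[R_n,F]$. Then $R_n\subseteq F_n$, and $[R_n,F_l]\subseteq R_{n+l}$ by the three subgroups lemma. Put $\fr_n=R_n/R_{n+1}$ and $\fr=\bigoplus_{n\ge2}\fr_n$.

As in \S\ref{prelim}, $\fr$ is a graded $\gr F$-module with a commuting operator $\pi$, and $X_j^2=\pi X_j$ on it. It is generated by $\fr_2$ under $\pi$ and the $X_j$. The natural map $\fr\to\gr F$ respects these operators. Choose lifts $\tilde y_i,\tilde c\in F$ of $y_i,c$, and let $\rho_i\in\fr_2$ be the class of $[x_i,\tilde y_i]$. It maps to $r_i$.

\begin{lemma}\label{count}
The $\rho_i$ form a basis of $\fr_2$, and the class of $\tilde c^{\,2}$ is $\sum\rho_i$. For $n=2,3,4$ the map $\fr_n\to\gr_nF$ is injective with image $J_n$, and $\gr_n\Gamma$ has dimension $5,6,5$ respectively. Moreover $R\cap F_5=R_5$.
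\end{lemma}

\begin{proof}
We have $F=E\rtimes\langle x_0\rangle$, where $E$ is the free pro-$2$ group on the four elements $x_jx_0$, $j\ne0$, and $x_0$ inverts each of them. The element $x_0$ acts trivially on the Frattini quotient of $E$, and hence on every factor of the lower $2$-central series of $E$. By induction, $F_n$ is the $n$th term of that series for $n\ge2$.

Therefore $\dim\gr_nF$ is the sum of the dimensions, in degrees at most $n$, of the free Lie algebra of rank $4$ \cite[Ch.~VIII, \S1]{HB}. Those dimensions are $4,6,20,60,\dots$. So $\dim\gr_nF=10,30,90$ for $n=2,3,4$, and Lemma~\ref{pent}(a) gives
\begin{equation}\label{lower}
\dim J_2\ge5,\qquad\dim J_3\ge24,\qquad\dim J_4\ge85 .
\end{equation}
We show that $\dim\fr_n$ is at most $5,24,85$ respectively.

\emph{Degree $2$.} The presentation $G=E/R$ is minimal. By Shafarevich \cite{Sh}, the relation rank of the $2$-tower group of an imaginary quadratic field exceeds its generator rank by at most $1$. So $\dim\fr_2\le5$. The $r_i$ are independent, so the $\rho_i$ form a basis, $\fr_2\to\gr_2F$ is injective, and the image of $\fr$ is $J$. By \eqref{id}, $\tilde c^{\,2}$ has image $\sum_{i<j}m_{ij}=\sum r_i$ in $\gr_2F$. So its class in $\fr_2$ is $\sum\rho_i$.

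\emph{A presentation of $\fr$.} Let $A=\F_2[\pi]\langle Y_1,\dots,Y_4\rangle$ be the free associative $\F_2[\pi]$-algebra, with $\pi$ and the $Y_j$ in degree $1$. Then $\dim A_1=5$ and $\dim A_2=21$. Put $Y_0=0$, and let $Y_j$ act on $\fr$ as $X_j+X_0$. By \eqref{inv}, the element
\[ Q_{ij}=(Y_i+Y_j)^2+\pi(Y_i+Y_j) \]
acts as $X_iX_j+X_jX_i$. The ten $Q_{ij}$ are linearly independent in $A_2$. So the five elements $q_i=Q_{i,i+1}+Q_{i,i+2}$ are independent, and $q_i$ acts as $r_i$.

Since $x_i$ inverts $[x_i,\tilde y_i]$, we have $X_i\rho_i=\pi\rho_i$, that is, $X_0\rho_i=(Y_i+\pi)\rho_i$. Also $X_0Y_j=Y_jX_0+Q_{0j}$ on $\fr$. So $\sum A\rho_i$ is stable under $X_0$. Hence the map $A^5\to\fr$, $(\alpha_i)\mapsto\sum\alpha_i\rho_i$, is onto.

\emph{Degree $3$.} Since $\tilde c$ commutes with $\tilde c^{\,2}$, we have $X_c\sum\rho_i=0$. This gives the nonzero relation
\[ \sum_i\sigma_i\rho_i=0,\qquad\sigma_i=\pi+\sum_{j\ne i}Y_j. \]
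So $\dim\fr_3\le25-1=24$. Note that $\sum\sigma_i=\pi$.

\emph{Degree $4$.} Multiplying the last relation by the elements $\alpha\in A_1$ gives a $5$-dimensional space of relations. Antisymmetry of the commutator on $R$ gives $15$ more:
\[ q_i\rho_i=0,\qquad q_i\rho_j+q_j\rho_i=0\quad(i<j). \]
These $15$ are independent in $A_2^5$ because the $q_i$ are independent. Their coefficients vanish in the commutative quotient $\F_2[\pi,Y_1,\dots,Y_4]/(Y_j^2+\pi Y_j)$ of $A$. In that quotient $\sum\alpha\sigma_i=\alpha\pi$ is nonzero for every nonzero $\alpha\in A_1$. So we have $20$ independent relations, and $\dim\fr_4\le105-20=85$.

Comparing with \eqref{lower}, we see that $\fr_n\to J_n$ is bijective for $n\le4$ and that equality holds in \eqref{lower}. By induction $R\cap F_n=R_n$ for $n\le5$. Hence $\gr_n\Gamma=\gr_nF/J_n$ for $n=2,3,4$.
\end{proof}

\subsection{Five dihedral quotients}
Let $\Lambda=\Z_2^2$ and $S_i=\{i,i+1,i+2\}$. Define a surjection $\partial_i:F\to\Lambda\rtimes\{\pm1\}$ by sending $x_i,x_{i+1},x_{i+2}$ to the involutions
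\[ v\mapsto-v,\qquad v\mapsto(1,0)-v,\qquad v\mapsto(0,1)-v, \]
and the other two generators to the identity. Put $T_i=\partial_i(R)\subseteq2\Lambda$. For $n\ge2$,
\[ \partial_i(F_n)=2^{n-1}\Lambda,\qquad\partial_i(R_n)=2^{n-2}T_i . \]

We claim that $\Lambda/T_i\cong\Cl_2(K_i)$. The quotient $(\Lambda/T_i)\rtimes\{\pm1\}$ of $\Gamma$ cuts out an abelian $2$-extension of $K_i$. This extension is unramified, since every inertia group meets $\Lambda/T_i$ trivially. Conversely, the Hilbert $2$-class field of $K_i$ lies in $L$ and has group $\Cl_2(K_i)\rtimes\{\pm1\}$ over $\Q$. In that group $x_j$ lies outside $\Cl_2(K_i)$ if $j\in S_i$, and is trivial otherwise. So the map from $F$ onto it factors through $\partial_i$. This proves the claim.

The map $\partial_i$ induces a map from $\fr$ to $\bigoplus_n2^nT_i/2^{n+1}T_i$. Identify each summand with $T_i/2T_i\cong\F_2^2$, and call the resulting map $\delta_i:\fr\to T_i/2T_i$. It is computed by two rules.
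\begin{enumerate}
\item[(i)] The operator $\pi$ becomes $1$. The operator $X_j$ becomes $1$ if $j\in S_i$, and $0$ otherwise.
\item[(ii)] $\delta_i(\rho_j)=0$ for $j\notin S_i$. The $\delta_i(\rho_j)$ with $j\in S_i$ are the three nonzero vectors of $T_i/2T_i$.
\end{enumerate}
For the last assertion, note that these three vectors span $T_i/2T_i$. Their sum is $0$ because $\partial_i(\tilde c)$ lies outside $\Lambda$ and so has order $2$.

By Lemma~\ref{count}, $\Gamma_5=F_5/R_5$. So the $\partial_i$ induce a $\Gamma$-equivariant homomorphism
\[ \varphi:\Gamma_5\longrightarrow B=\bigoplus_iB_i,\qquad B_i=16\Lambda/8T_i\cong2\Lambda/T_i . \]
By \eqref{redei}, $B_i$ is cyclic of order $h_i/4\ge2$. Let $\beta_i$ be its element of order $2$.

The map $\varphi$ is onto. Indeed, $\partial_i(e_j)=0$ for $j\ne i$, and the $e_j$ generate $\Gamma_2$ modulo $\Gamma_3$. So $\partial_i(e_i)$ generates $2\Lambda/T_i$, and $\varphi(e_i^8)$ generates the summand $B_i$.

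\begin{lemma}\label{comm}
We have $\varphi(C)=B[2]$, and
\[ \varphi([e_{i+2},e_{i+3}])=\beta_i,\qquad\varphi([e_{i+1},e_{i+3}])=\beta_{i-1}+\beta_i . \]
\end{lemma}

\begin{proof}
Let $u,v\in F_2$. By Lemma~\ref{pent}(c) and Lemma~\ref{count}, we can write $[u,v]=\rho f$ with $\rho\in R_4$ and $f\in F_5$. The class of $\rho$ in $\fr_4\cong J_4$ is the bracket of the classes of $u$ and $v$.

Since $\partial_i([u,v])=0$, the $i$th component of $\varphi([u,v])$ is $\partial_i(f)=-\partial_i(\rho)$. This lies in $4T_i/8T_i$, so it is killed by $2$. It is therefore $\beta_i$ if $\delta_i(\rho)\ne0$, and $0$ otherwise. In particular $\varphi(C)\subseteq B[2]$, and $\varphi([u,v])$ depends only on the classes of $u,v$ in $\gr_2\Gamma$.

By cyclic symmetry it suffices to prove the two formulas for $i=0$. From \eqref{jac} and \eqref{s} we obtain, in $\gr_4F$,
\begin{align*}
[m_{23},m_{34}]&=(\pi+X_3)(\pi+X_3+X_4)\,r_2,\\
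[m_{03},m_{12}]&=(\pi+X_3)(\pi+X_1+X_2)\,r_0+X_0(\pi+X_3)\,r_1 .
\end{align*}
The second line uses $X_3m_{12}=\pi m_{12}+(\pi+X_3)r_1$. These two brackets compute $\varphi([e_2,e_3])$ and $\varphi([e_3,e_1])$.

Replace each $r_l$ by $\rho_l$ and apply $\delta_j$. Both expressions vanish if $3\in S_j$, which leaves $j=0$ and $j=4$. The first expression gives $\delta_0(\rho_2)\ne0$ for $j=0$, and $0$ for $j=4$. The second gives $\delta_0(\rho_0+\rho_1)\ne0$ and $\delta_4(\rho_1)\ne0$.
\end{proof}

\subsection{End of the proof of Theorem \ref{A}}
The finite abelian group $\Gamma_5$ has five generators, so its subgroup $C$ needs at most five. By Lemma~\ref{comm}, $\varphi$ therefore induces an isomorphism $C/C^2\cong B[2]$. It follows that $\Gamma$ acts trivially on $C/C^2$, that the $[e_j,e_{j+1}]$ generate $C$, and that
\[ t=[e_1,e_2]\quad\text{and}\quad t'=[e_1,e_3][e_2,e_3] \]
are congruent modulo $C^2$.

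We show that $C^2=1$. The automorphisms of $C/C^4$ that are trivial on $C/C^2$ form an elementary abelian group, and they fix $C^2/C^4$ pointwise. So $N=\Gamma'$ centralizes $C/C^4$. Hence the commutator map $N\times N\to C/C^4$ is bilinear. It kills $\Gamma_4$, which is generated by the $e_j^4$.

By Lemma~\ref{pent}, modulo $\Gamma_4$ the element $x_2$ inverts $e_1$ and $e_2$ and fixes $e_3$. So modulo $C^4$ it fixes $t$ and inverts $t'$. It also fixes $t't^{-1}\in C^2/C^4$. Thus it both fixes and inverts $t'$, and $t^2\equiv t'^2\equiv1\pmod{C^4}$. By cyclic symmetry the same holds for every $[e_j,e_{j+1}]$. Hence $C^2=C^4$, so $C^2=1$ and
\[ \Cl_2(k_2)\cong C\cong(\Z/2)^5 . \]
In particular the tower has length exactly $3$.

Now $C$ is the whole $2$-torsion subgroup of $\Gamma_5$, and $\varphi$ is injective on it. So $\varphi$ is an isomorphism. Write $P=N/C$ additively. Since $\Gamma_4$ and $\Gamma_5$ are generated by the $e_j^4$ and the $e_j^8$, we have
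\[ 4P=\Gamma_4/C,\qquad 8P=\Gamma_5/C\cong B/B[2]\cong\prod_i\Z/(h_i/8). \]
By Lemma~\ref{count}, $|P/4P|=2^{11}$ and $\dim4P/8P=5$. The dimensions of $P/2P$, $2P/4P$, $4P/8P$ are nonincreasing, so they are $6,5,5$. Thus $P$ is the product of $\Z/2$ and five cyclic groups of order at least $8$. The formula for $8P$ shows that their orders are the $h_i$. \qed

\section{Proof of Theorem \ref{B}}\label{more}

Now the indices are $1,\dots,5$, and $X_c=X_1+X_2+X_3$. Put
\[ \overline M=\gr_{\ge2}\Gamma/\pi\gr_{\ge2}\Gamma. \]
By \eqref{inv}, the operators $X_j$ and $X_c$ have square zero on $\overline M$. Solving \eqref{rel} expresses the $m_{ij}$ in terms of five elements $u,v,w,s,t$:
{\small\[\setlength{\arraycolsep}{3.5pt}
\begin{array}{c|cccccccccc}
ij&12&13&14&15&23&24&25&34&35&45\\ \hline
\mathrm{I}&u&u+v&u+w&w&v&v+s&s&u+v&t&w+s\\
\mathrm{II}&u+v&v&u+w&v+w&u&u&s&t&v&w\\
\mathrm{III}&w&u+w&u+s&s&u&u&t&v&v&v+s\\
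\mathrm{IV}&w&s&w&t&w+s&v&v+s&u&u+s&u+v
\end{array}
\]}

In this section write $u_j$ for $X_ju\in\overline M_3$, and similarly for $v,w,s,t$. These $25$ elements span $\overline M_3$, and the relations $X_jm_{ij}=0$ reduce them to ten unknowns. The Jacobi identities for the triples $124$, $125$, $134$, $135$, $145$, $234$, $235$, $245$, $345$ say that the following expressions vanish.

\smallskip\noindent\emph{Type I}, where $z:=u_4=v_4=w_4=s_4$:
\begin{gather*}
s_1+w_2+z,\quad s_1+w_2+u_5,\quad w_3,\quad t_1+w_3+u_5+v_5,\quad s_1+z+u_5,\\
s_3+z,\quad t_2+s_3+v_5,\quad w_2+z+v_5,\quad w_3+s_3+t_4+u_5+v_5 .
\end{gather*}
Hence $t_1=w_2=t_2=s_3=u_5=z$.

\smallskip\noindent\emph{Type II}:
\begin{gather*}
w_2+v_4,\quad s_1+w_2+u_5,\quad t_1+w_3+v_4,\quad w_3,\quad v_4+u_5,\\
t_2,\quad s_3+u_5,\quad w_2+s_4+u_5,\quad w_3+v_4+t_5 .
\end{gather*}
Hence $t_1=w_2=s_3=v_4=u_5=t_5=:z$.

\smallskip\noindent\emph{Type III}:
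\begin{gather*}
s_2+w_4,\quad t_1+s_2+w_5,\quad v_1+s_3+w_4,\quad v_1+s_3+u_5+w_5,\quad v_1+u_5,\\
v_2,\quad v_2+t_3+u_5,\quad v_2+s_2+t_4+u_5,\quad s_3 .
\end{gather*}
Hence $v_1=t_1=s_2=t_3=w_4=u_5=:z$.

\smallskip\noindent\emph{Type IV}, where $z:=u_5=v_5=s_5$:
\begin{gather*}
v_1,\quad v_1+t_2+w_5,\quad u_1+s_4,\quad u_1+t_3+z,\quad u_1+v_1+t_4+w_5,\\
u_2+v_3+s_4,\quad u_2+v_3+w_5+z,\quad u_2+s_4+z,\quad v_3+s_4+z .
\end{gather*}
Hence $u_2=t_2=v_3=t_3=t_4=w_5=z$.

\smallskip
In each type the remaining unknowns are $0$, so $z$ spans $\overline M_3$. It lies in the image of each of $X_2,X_3,X_4,X_5$. It also lies in the image of $X_c$: it equals $X_cw$ in types I and II, and $X_cv$ in types III and IV. So these five operators kill $z$, and so does $X_1=X_c+X_2+X_3$.

Thus $\overline M_n=0$ for $n\ge4$. In other words $\gr_{n+1}\Gamma=\pi\gr_n\Gamma$ for $n\ge3$, and these spaces have dimension at most $6$. Fix $n$ so large that $\pi$ is bijective from degree $n$ on, and put $U=\Gamma_n$. Then $U^{2^j}=\Gamma_{n+j}$ and $[U,U]\subseteq U^4$, so $U$ is uniform. Hence $\Gamma$ is $2$-adic analytic, of dimension at most $6$ \cite[Chs.~4, 8, 9]{DDMS}. This proves the first assertion.

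Next we bound the fixed space of $c$ in the Lie algebra. From the table, $X_c\gr_1\Gamma$ is spanned in the four types by
\[ \{u,v,w+s,t\},\quad\{u,v,w+s,w+t\},\quad\{u,w,v+s,t\},\quad\{w,s,u+v,t\}. \]
The space $X_c\gr\Gamma$ is $\pi$-stable by \eqref{inv}, and its image in $\overline M$ contains $z$. So the graded $\F_2[\pi]$-module $\gr_{\ge2}\Gamma/X_c\gr\Gamma$ is cyclic. In particular $X_c:\gr_n\Gamma\to\gr_{n+1}\Gamma$ has corank at most $1$.

Let $\mathfrak u$ be the Lie lattice of $U$, and put $\mathfrak g=\mathfrak u\otimes\Q_2$. Since $c$ acts trivially on $\mathfrak u/2\mathfrak u=\gr_n\Gamma$, the operator $(1-c)/2$ is an idempotent endomorphism of $\mathfrak u$. Its reduction modulo $2$ is $\pi^{-1}X_c$. Therefore the fixed space of $c$ in $\mathfrak g$ has dimension at most $1$.

Suppose that $\Gamma$ is infinite. Its open subgroups have finite abelianization by class field theory, so $\mathfrak g$ is nonzero and perfect. Its maximal semisimple quotient has dimension at most $6$, so over $\overline\Q_2$ it is $\mathfrak{sl}_2$ or $\mathfrak{sl}_2\times\mathfrak{sl}_2$. An automorphism of the latter of order at most $2$ has a fixed space of dimension at least $2$. So the quotient is $\mathfrak{sl}_2$, and $c$ acts nontrivially on it. The adjoint action now gives a homomorphism $\Gamma\to\mathrm{PGL}_2(\overline\Q_2)$ with Zariski dense image, which is nontrivial on $c$.

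By Tate's theorem that $H^2(G_\Q,\Q/\Z)=0$ \cite[\S6]{Se}, this lifts to a continuous representation $\tau:G_\Q\to\mu\cdot\mathrm{SL}_2(\overline\Q_2)$, where $\mu$ is a finite group of scalars. The field cut out by $\tau$ lies in a finite extension of $L$. So $\tau$ is finitely ramified and has finite inertia at $2$. It is irreducible and has infinite image. It is odd because complex conjugation maps to a nonscalar involution. This contradicts (FM). \qed

\begin{thebibliography}{DDMS}
\bibitem[AP]{AP} E. Ahlqvist and R. Pink, \emph{Schur $\sigma$-groups of type $(3,3)$ for $p=3$}, arXiv:2602.09889.
\bibitem[Be]{Be} E. Benjamin, \emph{On the $2$-class field tower conjecture for imaginary quadratic number fields with $2$-class group of rank $4$}, J. Number Theory 154 (2015), 118--143.
\bibitem[BW]{BW} N. Boston and J. Wang, \emph{The $2$-class tower of $\Q(\sqrt{-5460})$}, arXiv:1710.10681.
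\bibitem[Bu]{Bu} M. R. Bush, \emph{Computation of Galois groups associated to the $2$-class towers of some quadratic fields}, J. Number Theory 100 (2003), 313--325.
\bibitem[DDMS]{DDMS} J. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.
\bibitem[Ge]{Ge} F. Gerth III, \emph{The $4$-class ranks of quadratic fields}, Invent. Math. 77 (1984), 489--515.
\bibitem[GS]{GS} E. S. Golod and I. R. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 261--272.
\bibitem[Ha]{Ha} F. Hajir, \emph{On a theorem of Koch}, Pacific J. Math. 176 (1996), 15--18; correction, 196 (2000).
\bibitem[HB]{HB} B. Huppert and N. Blackburn, \emph{Finite groups II}, Springer, 1982.
\bibitem[Ko]{Ko} H. Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.
\bibitem[LM]{LM} J. Labute and J. Min\'a\v c, \emph{Mild pro-$2$-groups and $2$-extensions of $\Q$ with restricted ramification}, J. Algebra 332 (2011), 136--158.
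\bibitem[Lu]{Lu} Y. Luo, \emph{On Boston's unramified conjecture for $\mathrm{GL}_2$ and McLeman's $(3,3)$-conjecture}, arXiv:2609.37252.
\bibitem[Ma]{Ma} J. Martinet, \emph{Tours de corps de classes et estimations de discriminants}, Invent. Math. 44 (1978), 65--73.
\bibitem[Mo]{Mo} A. Mouhib, \emph{Infinite Hilbert $2$-class field tower of quadratic number fields}, Acta Arith. 145 (2010), 267--272.
\bibitem[No]{No} H. Nover, \emph{Computation of Galois groups associated to the $2$-class towers of some imaginary quadratic fields with $2$-class group $C_2\times C_2\times C_2$}, J. Number Theory 129 (2009), 231--245.
\bibitem[OA]{OA} OpenAI, \emph{Unrestricted pro-modularity at the prime two}, preprint, October 2026, github.com/openai/math.
\bibitem[Pa]{Pa} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022), e7; arXiv:2008.07099.
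\bibitem[Re]{Re} L. R\'edei, \emph{Arithmetischer Beweis des Satzes \"uber die Anzahl der durch vier teilbaren Invarianten der absoluten Klassengruppe im quadratischen Zahlk\"orper}, J. Reine Angew. Math. 171 (1934), 55--60.
\bibitem[Se]{Se} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, in Algebraic number fields (Durham, 1975), Academic Press, 1977, 193--268.
\bibitem[Sh]{Sh} I. R. Shafarevich, \emph{Extensions with prescribed ramification points}, Publ. Math. IH\'ES 18 (1963), 71--95.
\bibitem[Su]{Su} Y. Sueyoshi, \emph{Infinite $2$-class field towers of some imaginary quadratic number fields}, Acta Arith. 113 (2004), 251--257.
\bibitem[Wa]{Wa} V. Y. Wang, \emph{On Hilbert $2$-class fields and $2$-towers of imaginary quadratic number fields}, J. Number Theory 160 (2016), 492--515.
\end{thebibliography}

\end{document}
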